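\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Varieties with a Big Linear Representation]{Holomorphic Maps from $\C^p$ into Varieties with a Big Linear Representation}
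\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\overline X$ be a smooth projective variety with an ample divisor $H$ and a simple normal crossing divisor $D+E$. Suppose that the fundamental group of $X=\overline X\setminus D$ has a big complex linear representation, which need not be reductive. We show that for every $\eps>0$, all nonconstant holomorphic maps $f:\C^p\to X$ not contained in a certain proper Zariski closed subset satisfy
\[
T_f(r,K_{\overline X}+D+E)\leq_{\mathrm{exc}}N_f^{[1]}(r,E)+\eps T_f(r,H).
\]
In particular, the logarithmic Green--Griffiths--Lang conjecture holds for $X$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CDY}, Cadorel, Deng and Yamanoi proved the logarithmic Green--Griffiths--Lang conjecture for varieties whose fundamental group has a big reductive representation. A representation $\varrho$ of $\pi_1(X)$ is \emph{big} if there are countably many proper closed subvarieties $Z_m\subset X$ with the following property: for every positive-dimensional closed subvariety contained in no $Z_m$, the fundamental group of its normalization has infinite image under $\varrho$. For entire curves, that is, nonconstant holomorphic maps from $\C$, their result reads as follows.

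\begin{theoremA}\label{thm:A}
Let $X$ be a smooth quasi-projective variety with a big reductive representation $\pi_1(X)\to\mathrm{GL}_N(\C)$. Then $X$ is of log general type if and only if its entire curves lie in a proper Zariski closed subset.
\end{theoremA}

Deng and Yamanoi \cite{DY} treated arbitrary big linear representations in positive characteristic. Brunebarbe \cite{Bru} treated projective varieties with a large complex representation, reductive or not. To our knowledge, the case of a non-reductive complex representation on a non-compact variety has remained open. We settle it by proving, for every big complex representation, the Second Main Theorem conjectured by Griffiths and Vojta. We use the notation of \cite{NW}, and write $\leq_{\mathrm{exc}}$ for an inequality valid outside a set of $r$ of finite measure.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\overline X$ be a smooth complex projective variety, $H$ an ample divisor, and $D+E$ a reduced simple normal crossing divisor. Suppose that $X=\overline X\setminus D$ has a big representation $\varrho:\pi_1(X)\to\mathrm{GL}_N(\C)$. For every $p\geq1$ and $\eps>0$ there is a proper Zariski closed subset $Z\subset X$ such that every nonconstant holomorphic map $f:\C^p\to X$ with $f(\C^p)\not\subset Z$ satisfies
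\begin{equation}\label{eq:main}
T_f(r,K_{\overline X}+D+E)\leq_{\mathrm{exc}}N_f^{[1]}(r,E)+\eps T_f(r,H).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:GGL}
Theorem~\ref{thm:A} holds without the hypothesis that the representation is reductive.
\end{corollary}

For a Zariski dense map into a semi-abelian variety, truncation level one is due to Noguchi--Winkelmann--Yamanoi \cite{NWY} when $p=1$, and to Wang \cite{Wang} for all $p$. For projective varieties of maximal Albanese dimension and $p=1$, inequality \eqref{eq:main} is due to Yamanoi \cite{Y15}. The paper \cite{CDY} also studies maps from the punctured disc, which we do not consider.

The following example shows what Theorem~\ref{thm:A} misses. Let $L$ be a line bundle of degree one on an elliptic curve, and let $L^\times$ be the complement of its zero section. Compactify $L^\times\times L^\times$ as a product of ruled surfaces, and let $X\subset L^\times\times L^\times$ be a general hyperplane section. This threefold is of log general type. By the Lefschetz theorem, $\pi_1(X)$ is a product of two Heisenberg groups, and a faithful unipotent representation is big. A reductive representation has virtually abelian image. It is therefore finite on the center, and hence on the fibers of the map from $X$ to the abelian surface, so it is not big.

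By a \emph{torus bundle} we mean a principal $\mathbb G_m^k$-bundle over an abelian variety. We reduce the Main Theorem to torus bundles, and there two difficulties appear. A torus bundle with a nonzero Chern class is not an algebraic group, so the translation arguments of \cite{NWY,Wang} do not apply. Also, the projection of $f$ to the abelian variety may grow as fast as $f$, so the fibers are not slowly moving targets.

The idea we take from Wang \cite{Wang} concerns the GCD estimate, which says that $f$ rarely meets a subvariety of codimension two. Following Yamanoi \cite{Y04}, one constructs an auxiliary divisor having contact of order $l$ with $f$ at each such meeting. Wang imposes the contact along a single generic constant direction of $\C^p$. This costs $l+1$ conditions instead of about $l^p$, and it still detects the divisorial multiplicity. We observe that the argument needs no group law. It only needs a finitely generated ring over the small functions that is stable under differentiation. We obtain such a ring by lifting $f$ to the universal vector extension of the abelian variety. The ring is a sum of pairwise non-isomorphic simple differential modules, and this fact replaces the translation arguments. The use of logarithmic derivatives as small coefficients goes back to \cite{NWY}; see also \cite{GSW}.

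Varieties are irreducible and quasi-projective. A morphism is called generically finite if it is generically finite onto its image.

\section{Big Representations and Torus Bundles}

A dominant morphism of normal varieties has image of finite index on fundamental groups. Hence a big representation remains big after pull-back by a generically finite morphism from a smooth variety whose image lies in no $Z_m$. We first remove the semisimple part of the representation.

\begin{theorem}[\cite{CDY}]\label{thm:CDY}
Let $X$ be smooth and let $\varrho:\pi_1(X)\to\mathrm{GL}_N(\C)$. There are a smooth variety $X'$, proper and birational over a finite \'etale cover of $X$, and a dominant morphism $h:X'\to S$ to a smooth variety, such that:
\begin{enumerate}
\item $S$ is a point, or $S$ is of log general type and its entire curves lie in a proper Zariski closed subset;
\item the pull-back of $\varrho$ to any smooth variety mapping into a fiber of $h$ has solvable image.
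\end{enumerate}
\end{theorem}

This combines two results of \cite{CDY}. After a finite \'etale cover, the Zariski closure $G$ of the image is connected. The first result, based on Koll\'ar's Shafarevich map, gives $X'$ and $h$ such that the representation into $G/\operatorname{Rad}G$ is the pull-back of a big representation of $\pi_1(S)$. The second says that a variety with a big Zariski dense representation into a semisimple group satisfies (1).

The next proof uses weights in the manner of Katzarkov \cite{Kat} and Aguilar--Campana \cite{AC}. Torus bundles also appear in Rogov's work on higher Albanese maps \cite{Rog}.

\begin{proposition}\label{prop:nil}
Let $V$ be a smooth variety with a big representation whose image $\Gamma$ is torsion-free and nilpotent. Then $V$ has a generically finite morphism to a torus bundle.
\end{proposition}

\begin{proof}
Let $\overline V$ be a smooth projective compactification with normal crossing boundary, and let $\alpha:\overline V\to A$ be its Albanese map. Thus $\alpha^*:\Pic^0A\to\Pic^0\overline V$ is an isomorphism. Let $\Pi\subset\Pic A$ consist of the line bundles whose pull-back to $V$ is trivial. This group is finitely generated, because $\Pi\cap\Pic^0A$ embeds in the subgroup of $\Pic\overline V$ generated by the boundary components.

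Choose generators $L_1,\dots,L_k$ of $\Pi$. Trivializations on $V$ give lifts $V\to L_i^\times$ of $\alpha$. Let $M$ be the fiber product over $A$ of the $L_i^\times$ and the quasi-Albanese variety of $V$. It is a torus bundle, and we have a morphism $V\to M$. Let $Z\to V$ be a morphism from a smooth curve which becomes constant in $M$. Since the representation is big, it suffices to show that $\pi_1(Z)$ has trivial image in $\Gamma$.

Take a base point on $Z$. Let $\fg$ be the rational Malcev Lie algebra of the largest quotient of $\pi_1(V)$ with the same nilpotency class as $\Gamma$. Let $\fz\subset\fg$ be the image of the corresponding Lie algebra of $Z$. We must prove that $\fz=0$. By Morgan and Hain \cite{Mor,Hain}, these Lie algebras carry functorial mixed Hodge structures, compatible with the bracket, which induce the usual ones on $H_1$. In particular $\fg=W_{-1}\fg$ and $\fg/W_{-2}\fg=H_1(A,\Q)$.

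The quasi-Albanese map contracts $Z$, so $\fz\subset[\fg,\fg]\subset W_{-2}\fg$. Hence $\Gr^W_{-2}\fz$ is a quotient of $\Gr^W_{-2}H_1(Z,\Q)$ and has type $(-1,-1)$. It lies in $\Gr^W_{-2}[\fg,\fg]$, which is a quotient of $\bigwedge^2H_1(A,\Q)$ and is therefore semisimple.

Suppose that $\Gr^W_{-2}\fz\neq0$. Then some morphism of Hodge structures $\ell:\Gr^W_{-2}[\fg,\fg]\to\Q(1)$ is nonzero on it, and $\lambda=\ell\circ[\ ,\ ]\in H^2(A,\Q)$ is a Hodge class. Extend $\ell$ to a linear form on $W_{-2}\fg$ vanishing on $W_{-3}\fg$. Then $\fg/\ker\ell$ is a central extension of $H_1(A,\Q)$ by $\Q$. We obtain a lift
\[
\varphi:\pi_1(V)\longrightarrow\Gamma_\lambda
\]
of $\alpha_*$ to the central extension $\Gamma_\lambda$ of $\pi_1(A)$ by $\Q$ with class $\lambda$. By the choice of $\ell$, it is nontrivial on $\pi_1(Z)$.

The existence of $\varphi$ shows that $\alpha^*\lambda$ vanishes in $H^2(V,\Q)$. On $\overline V$ it is thus a combination of boundary classes. By the Lefschetz $(1,1)$ theorem, and after twisting by $\Pic^0A$, a nonzero multiple of $\lambda$ equals $c_1(L)$ for some $L\in\Pi$. By the construction of $M$, some lift $V\to L^\times$ of $\alpha$ is constant on $Z$. Since $\pi_1(L^\times)$ embeds in $\Gamma_\lambda$ over $\pi_1(A)$, this gives a second lift $\varphi'$ of $\alpha_*$, trivial on $\pi_1(Z)$. The two lifts differ by a homomorphism $\pi_1(V)\to\Q$. Such a homomorphism comes from the quasi-Albanese variety, so it too is trivial on $\pi_1(Z)$. This is a contradiction.

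Therefore $\fz$ has weights at most $-3$. Its abelianization is a quotient of $H_1(Z,\Q)$, whose weights are $-1$ and $-2$. So the abelianization vanishes, and $\fz=0$.
\end{proof}

\begin{proposition}\label{prop:solv}
Let $V$ be a smooth variety with a big linear representation having solvable image. Then some finite \'etale cover of $V$ has either a dominant morphism to a hyperbolic curve or a generically finite morphism to a torus bundle.
\end{proposition}

\begin{proof}
After a finite \'etale cover, the image is torsion-free and its Zariski closure is a connected solvable group $T\ltimes U$, with $T$ a torus and $U$ unipotent. If this group is nilpotent, apply Proposition~\ref{prop:nil}. Otherwise $T$ acts nontrivially on $U/[U,U]$, so the group maps onto the affine group of the line. This gives a character $\chi$ of $\pi_1(V)$ of infinite order with $H^1(V,\chi)\neq0$.

By Arapura's theorem \cite{Ara}, in the form of \cite[Theorem~1]{ACM}, such a character is the pull-back of a character $\chi'$ under a surjective orbifold morphism $V\to\Sigma$ to an orbifold curve, with $H^1(\pi_1^{\mathrm{orb}}(\Sigma),\chi')\neq0$. Since $\chi'$ has infinite order, $\pi_1^{\mathrm{orb}}(\Sigma)$ is not virtually abelian. Thus $\Sigma$ has a finite orbifold cover which is a hyperbolic curve. The induced finite \'etale cover of $V$ dominates this curve.
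\end{proof}

\section{Generic Entire Points and Smallness}

We keep the notation of the Main Theorem. To obtain an exceptional set independent of $f$, we study many maps at once. Let $\mathcal S$ be a countable set of nonconstant holomorphic maps $f:\C^p\to X$ whose images have Zariski dense union. The sets $\{f\in\mathcal S: f(\C^p)\not\subset Z\}$, for $Z\subsetneq X$ closed, have the finite intersection property. Fix an ultrafilter containing them. The words \emph{almost all $f$} refer to this ultrafilter, and every estimate below is asserted for almost all $f$.

Let $\cM$ be the ultrapower of the field of meromorphic functions on $\C^p$. An element $u\in\cM$ is a family $(u_f)$, and two families are identified if they agree for almost all $f$. The derivations $\partial_j=\partial/\partial z_j$ act on $\cM$. Their common field of constants is the ultrapower $C$ of $\C$, an algebraically closed field with the cardinality of the continuum.

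A variety $V$ over $C$ involves finitely many coefficients, so it specializes to a complex variety $V_f$ for almost all $f$. The same holds for morphisms and forms, and constructible properties are preserved. A point $y\in V(\cM)$ is a family of meromorphic maps $y_f$ from $\C^p$ to $V_f$. We call $y$ \emph{entire} if almost all $y_f$ are holomorphic maps to $V_f$ outside an analytic set of codimension at least two. The complement of such a set is simply connected, so entire points lift to finite \'etale covers. They also lift through a proper birational morphism, provided they lie in the locus over which it is an isomorphism.

The maps $f$ themselves define an entire point $x\in X(\cM)$. It is generic over $\C$, so that $\C(X)\subset\cM$.

\begin{proposition}\label{prop:reduction}
There are a torus bundle $M\to A$ over $C$ and an entire point $g\in M(\cM)$ such that $C(x,g)$ is finite over both $C(x)$ and $C(g)$.
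\end{proposition}

\begin{proof}
Take $h:X'\to S$ as in Theorem~\ref{thm:CDY}, and lift $x$ to an entire point $x'$ of $X'$. The point $h(x')$ is generic in $S$ over $\C$. So for almost all $f$, the image of $h\circ x'_f$ is not contained in the closure of the entire curves of $S$. The lines of $\C^p$ meeting a given analytic set of codimension two form a null set. Hence $h\circ x'_f$ is constant on a dense set of lines, and so is constant. Thus $h(x')\in S(C)$.

Let $V$ be a resolution of the Zariski closure of $x'$ in $X'_C$. It maps into a fiber of $h$. On each connected finite \'etale cover of $V$, the point $x'$ lifts to an entire point which is generic over $C$. By Picard's theorem, an entire point of a hyperbolic curve is a $C$-point. So no such cover dominates a hyperbolic curve.

Choose a countable field $k\subset\C$ over which $h$ and the subvarieties $Z_m\subset X'$ from the definition of bigness are defined. There is a field isomorphism $\iota:C\to\C$ fixing $k$. It turns $V$ into a complex variety $V^\iota$ with a generically finite morphism to a fiber of $h$. The image lies in no $Z_m$, because $x'$ lies in none. Hence $V^\iota$ has a big representation with solvable image. Apply Proposition~\ref{prop:solv} and transport the result by $\iota^{-1}$. We obtain a finite \'etale cover $V_1\to V$ and a generically finite morphism $V_1\to M$. Let $g$ be the image of a lift of $x'$ to $V_1$.
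\end{proof}

Write $T_f(r)=T_f(r,H)$. Let $S_f(r)$ denote any function which is $o(T_f(r))$ outside a set of finite measure. Call $u\in\cM$ \emph{small} if $T(r,u_f)=S_f(r)$. Call it \emph{moderate} if $T(r,u_f)\leq c\,T_f(r)+S_f(r)$ with $c$ independent of $f$. A root $u$ of a monic polynomial with coefficients $a_i$ satisfies $T(r,u)\leq\sum T(r,a_i)+O(1)$, and the same holds for the proximity function $m(r,\cdot)$. So both classes are fields which contain $C$ and are algebraically closed in $\cM$. In particular, the elements of $C(x,g)$ are moderate. We denote the field of small elements by $K$.

The universal cover of $M_f$ is a complex vector space, so $g_f$ is holomorphic on $\C^p$ by Hartogs' theorem. It is nonconstant, since $x\notin X(C)$. A nonconstant holomorphic map to an abelian variety or to a torus has characteristic $\gg r$. Hence $\log r=S_f(r)$. Vitter's lemma on the logarithmic derivative \cite{Vit} now gives
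\begin{equation}\label{eq:LDL}
m(r,\partial^\alpha u_f/u_f)=S_f(r)
\end{equation}
for every moderate $u\neq0$ and every multi-index $\alpha$. In particular, $K$ is stable under the $\partial_j$.

Let $g_A\in A(\cM)$ be the projection of $g$, and lift $g_{A,f}$ to $w_f:\C^p\to\Lie A_f$. Let $q:A^\natural\to A$ be the universal vector extension. It is an extension of $A$ by a vector group, and $H^1(A,\cO)\to H^1(A^\natural,\cO)$ is zero. Choose complex linear sections $\sigma_f:\Lie A_f\to\Lie A^\natural_f$ and put
\[
y_f=\exp(\sigma_fw_f).
\]
This defines a point $y\in A^\natural(\cM)$ above $g_A$.

Choose finitely many sections $\vartheta_i$ of an ample line bundle on $A$, without common zero, such that $M$ is trivial over each affine set $U_i=\{\vartheta_i\neq0\}$. Choose compact subsets of the $U_{i,f}$ which cover $A_f$. We discard the $U_i$ not containing $g_A$, since $g_{A,f}$ misses them, and call the others \emph{charts}. For a chart $U$, let $m_U(r,\cdot)$ be the part of the integral $m(r,\cdot)$ coming from the points that $g_{A,f}$ sends to the chosen compact subset of $U_f$. Thus $m\leq\sum_Um_U$.

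Let $\cO_U\subset\cO_U^\natural\subset\cM$ be the $K$-algebras generated by the values of $\cO(U)$ at $g_A$ and of $\cO(q^{-1}U)$ at $y$, respectively. Let $\Lambda$ be the character lattice of the structure group of $M$. A trivialization over $U$ gives fiber coordinates $e_\chi=e_{\chi,U}$, multiplicative in $\chi\in\Lambda$. We use the same symbols for their values at $g$.

\begin{lemma}\label{lem:small}
Let $U$ be a chart.
\begin{enumerate}
\item The logarithmic derivatives $\xi_j=(\sigma_f\partial_jw_f)$ of $y$ lie in $\Lie A^\natural\otimes_CK$. Hence $\cO_U^\natural$ is stable under the $\partial_j$.
\item Every $\phi\in\cO_U^\natural$ is moderate and satisfies $m_U(r,\phi_f)=S_f(r)$.
\item We have $\partial_je_\chi\in\cO_U^\natural e_\chi$ for all $j$ and $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Jensen's formula to an invariant K\"ahler form on $A_f$. It shows that the mean of $|w_f|^2$ on the sphere of radius $r$ is $O(T_{g_{A,f}}(r)+1)$. By concavity of the logarithm, the coordinates of $w$ are small, and so are their derivatives. For $\phi\in\cO(q^{-1}U)$ we have $\partial_j(\phi(y))=(\xi_j\phi)(y)$.

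(2) We may assume that $\phi$ is the value of a function in $\cO(q^{-1}U)$. The period lattice of $A_f^\natural$ maps isomorphically onto that of $A_f$. So there is a real linear section $\sigma'_f$ for which $\exp\circ\,\sigma'_f$ descends to a continuous section of $q$. The map $y_f$ differs from this section by the vector $(\sigma_f-\sigma'_f)w_f\in\ker q$. Since $\phi$ is polynomial along the fibers of $q$, we get $\log^+|\phi_f|=O(\log^+|w_f|+1)$ over the compact subset of $U_f$. This proves the estimate for $m_U$.

Let $U=U_i$. There is an integer $k$ such that $(\vartheta_i/\vartheta_j)^k\phi$ is regular on $q^{-1}U_j$ for all $j$. This bounds the poles of $\phi_f$. Together with the estimate just proved, applied on each chart, it gives
\[
T(r,\phi_f)\leq k\sum_jT\bigl(r,(\vartheta_j/\vartheta_i)\circ g_{A,f}\bigr)+S_f(r).
\]
So $\phi$ is moderate.

(3) The bundle $\Omega_A^1$ is trivial. Hence the cocycle $d\log(e_{\chi,U_i}/e_{\chi,U_j})$ becomes a coboundary $\alpha_i-\alpha_j$ on $A^\natural$, where $\alpha_i$ is a regular $1$-form on $q^{-1}U_i$. The forms $d\log e_{\chi,U_i}-\alpha_i$ glue to a regular form on $M\times_AA^\natural$. Let $\beta\in\cM$ be its value on $\partial_j(g,y)$. The functions $\beta_f$ are entire, and on every chart
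\[
\beta-\partial_je_{\chi,U}/e_{\chi,U}\in\cO_U^\natural .
\]
By (2) and \eqref{eq:LDL}, $m(r,\beta_f)=S_f(r)$. So $\beta\in K$, and (3) follows.
\end{proof}

Let $Y\subset A^\natural_K$ and $B\subset A_K$ be the Zariski closures of $y$ and $g_A$ over $K$. They are geometrically irreducible, since $K$ is algebraically closed in $\cM$. We have $\cO_U=\cO(B\cap U)$ and $\cO_U^\natural=\cO(Y\cap q^{-1}U)$. The next lemma belongs to Kolchin's theory of primitive extensions \cite{Kol}; we include a proof.

\begin{lemma}\label{lem:kolchin}
Over $\overline K$, the variety $B$ is a translate of an abelian subvariety defined over $C$. The ring $\cO_U^\natural$ is a polynomial ring over $\cO_U$, and it has no nonzero proper differential ideal.
\end{lemma}

\begin{proof}
The operators $\partial_j+\xi_j$ are derivations of the structure sheaf of $A^\natural_{\overline K}$. They commute with the invariant vector fields defined over $C$. Call a closed subvariety \emph{stable} if they preserve its ideal. For example, $Y_{\overline K}$ is stable.

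Let $W$ be stable, and suppose that $\overline K(W)$ has field of constants $C$. The generic tangent space of $W$ is a subspace of $\Lie A^\natural\otimes_C\overline K(W)$ which is preserved by differentiation of the coefficients. Its reduced echelon basis is therefore constant. So $W$ is tangent to a space $\mathfrak h\subset\Lie A^\natural$ of invariant vector fields with $\dim\mathfrak h=\dim W$. It follows that $W$ is a coset of the identity component $G_W$ of its stabilizer, whose Lie algebra is $\mathfrak h\otimes\overline K$. A connected subgroup is determined by its Lie algebra, so $G_W$ is defined over $C$.

This applies to $Y_{\overline K}$, whose function field is algebraic over $K(y)\subset\cM$. Hence $B$ is geometrically a coset of $q(G_Y)$, and $Y\to B$ is a torsor under the vector group $G_Y\cap\ker q$. Such a torsor is trivial over an affine set.

Suppose that $\cO_U^\natural$ has a nonzero proper differential ideal. Its minimal primes over $\overline K$ are differential, so there is a minimal stable subvariety $W\subsetneq Y_{\overline K}$. A constant $u\in\overline K(W)\setminus C$ would be transcendental over $\overline K$, and for general $c\in C$ the equation $u=c$ would give a smaller stable subvariety. So $W$ is a coset of $G_W$. The image of $W$ in $A^\natural/G_W$ is a $\overline K$-point with the same logarithmic derivatives as the image of $y$. Their difference has constant coordinates, so it is a $C$-point. Thus $Y_{\overline K}$ lies in a single coset of $G_W$, a contradiction.
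\end{proof}

Let $\Lambda_0=\{\chi\in\Lambda:e_\chi\in K(B)\}$, which does not depend on the chart. Choose a subgroup $\Lambda'\subset\Lambda$ of maximal rank with $\Lambda'\cap\Lambda_0=0$, and put
\[
R_U=\sum_{\chi\in\Lambda'}\cO_Ue_\chi,\qquad R_U^\natural=\sum_{\chi\in\Lambda'}\cO_U^\natural e_\chi .
\]
By Lemma~\ref{lem:small}, $R_U^\natural$ is a finitely generated $K$-algebra of moderate elements, stable under the $\partial_j$.

\begin{lemma}\label{lem:simple}
These sums are direct. If $s=\sum s_\chi e_\chi\in R_U^\natural$ and $s_\chi\neq0$, then
\begin{equation}\label{eq: recover}
e_\chi=\sum_\alpha a_\alpha\,\partial^\alpha s
\end{equation}
for finitely many $a_\alpha\in\cO_U^\natural$. In particular, $R_U^\natural$ has no nonzero proper differential ideal.
\end{lemma}

\begin{proof}
Each $\cO_U^\natural e_\chi$ is a module over the ring of differential operators $\cO_U^\natural[\partial_1,\dots,\partial_p]$. It is simple by Lemma~\ref{lem:kolchin}. An isomorphism between two of these modules sends $e_\chi$ to $ue_{\chi'}$, where $u$ is a unit of $\cO_U^\natural$. Since $\cO_U^\natural$ is a polynomial ring over $\cO_U$, we have $u\in K(B)$. Moreover $ue_{\chi'}/e_\chi$ is killed by all $\partial_j$, so it lies in $C$. Hence $\chi'-\chi\in\Lambda_0$, and $\chi=\chi'$.

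A sum of pairwise non-isomorphic simple modules is direct, and each of its submodules is the sum of some of them. Apply this to the submodule generated by $s$.
\end{proof}

Thus $R_U$ is a Laurent polynomial ring over $\cO_U$, and $R_U^\natural$ is a polynomial ring over $R_U$. The fraction field $F_0$ of $R_U$ does not depend on $U$. By Proposition~\ref{prop:reduction} and the choice of $\Lambda'$, the field
\[
F=K(x,g)
\]
is finite over both $F_0$ and $K(x)$.

For $s=\sum s_\chi e_\chi\in R_U$ put $\supp s=\{\chi:s_\chi\neq0\}$. Each surjective homomorphism $\rho:\Lambda'\to\mathbb Z$ defines a divisorial valuation $v_\rho$ of $F_0/K$, independent of $U$, by $v_\rho(s)=\min\rho(\supp s)$. We call the extensions of the $v_\rho$ to $F$ \emph{toric}. We call a valuation of $F$ \emph{unramified} if it extends, with ramification index one, the valuation of a height one prime of some $R_U$. Valuations are normalized to have value group $\mathbb Z$.

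\begin{proposition}\label{prop:prox}
If $u\in F$ satisfies $v(u)\geq0$ for every toric valuation $v$, then $m(r,u_f)=S_f(r)$.
\end{proposition}

\begin{proof}
The coefficients of the minimal polynomial of $u$ over $F_0$ are integral at every $v_\rho$. So we may assume that $u\in F_0$. Fix a chart $U$ and write $u=s'/s$ with $s,s'\in R_U$. The hypothesis says that $\supp s'$ lies in the convex hull of $\supp s$. At each point of $\C^p$ over $U_f$, the function $\chi\mapsto\log|e_{\chi,f}|$ is linear. Hence $|e_{\chi',f}|\leq\max_{\chi\in\supp s}|e_{\chi,f}|$ for all $\chi'\in\supp s'$. By \eqref{eq: recover} we obtain
\[
|u_f|\leq\Phi_f\max_\alpha|\partial^\alpha s_f/s_f|,
\]
where $\alpha$ runs over a finite set and $\Phi_f$ is a polynomial in the absolute values of finitely many $\phi_f$ with $\phi\in\cO_U^\natural$. Lemma~\ref{lem:small}(2) and \eqref{eq:LDL} give $m_U(r,u_f)=S_f(r)$. Now sum over the charts.
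\end{proof}

\section{The Directional GCD Estimate}

Fix a chart $U$. Choose generators $\phi_1,\dots,\phi_k$ of the $K$-algebra $R_U^\natural$ which are values at $(g,y)$ of regular functions on the part of $M\times_AA^\natural$ over $U$. We say that a prime divisor $\fp$ of $\C^p$ \emph{lies over $U$} if $g_{A,f}(\fp)$ meets $U_f$. The $\phi_{i,f}$ have no pole along such a divisor. Every prime divisor lies over some chart.

Suppose that we are given finitely many elements of $\cM$ which are integral over $R_U^\natural$. Writing their integral equations in terms of the $\phi_i$ involves finitely many coefficients from $K$. Let $\kappa_f(\fp)\geq0$ be the largest pole order of these coefficients along $\fp$. Then each given element $u$ satisfies
\begin{equation}\label{eq:kappa}
\ord_\fp u_f\geq-\kappa_f(\fp)
\end{equation}
for every $\fp$ over $U$, and the divisor $\sum\kappa_f(\fp)\fp$ has counting function $S_f(r)$. In each of the next two proofs, $\kappa_f$ is formed from all the elements that occur in that proof.

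\begin{theorem}[GCD estimate]\label{thm:gcd}
Let $b_1,\dots,b_h$ generate an ideal $I\subset R_U^\natural$ of height at least two, or the unit ideal. Let $\eps>0$. The prime divisors over $U$ along which all $b_{i,f}$ vanish, each counted once, have counting function at most $\eps T_f(r)+S_f(r)$.
\end{theorem}

\begin{proof}
If $1=\sum a_ib_i$, then $\kappa_f(\fp)>0$ for each of these divisors, and we are done. So let $I$ be proper, put $d=\dim R_U^\natural\geq2$, and assume that $b_1\neq0$.

\smallskip\noindent{\bf $\bullet$ The direction.}
We follow \cite[Lemma~3.1]{Wang}. The constant vectors tangent to a given prime divisor at all its smooth points form a proper subspace of $\C^p$. The zero divisor of $b_{1,f}$ has countably many components. So we can choose $a_f\in\C^p$ transverse to each of them at a general point. This defines $a\in C^p$ and a derivation $\delta=\sum a_j\partial_j$, which preserves $K$ and $R_U^\natural$.

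\smallskip\noindent{\bf $\bullet$ The auxiliary function.}
Let $R_m\subset R_U^\natural$ consist of the polynomials of degree at most $m$ in the $\phi_i$. There are constants $c_0,c_1,c_2$, independent of $m$ and $f$, such that
\[
\delta R_m\subset R_{m+c_0},\qquad \dim_KR_m\geq m^d/d!,\qquad \dim_K R_m/(I\cap R_m)\leq c_1m^{d-2}
\]
for $m\geq1$, and such that $T(r,P_f)\leq c_2mT_f(r)+S_f(r)$ for each $P\in R_m$.

Put $V_j=\{P\in R_m:\delta^iP\in I\text{ for }0\leq i<j\}$. By the Leibniz rule, $V_j$ is a $K$-subspace, and $P\mapsto\delta^jP\bmod I$ is $K$-linear on $V_j$ with kernel $V_{j+1}$. Therefore
\[
\dim_KV_{l+1}\geq m^d/d!-(l+1)c_1(m+c_0l)^{d-2}.
\]
Fix an integer $\lambda>c_2/\eps$ and take $l=\lambda m$. The subtracted term is $O(m^{d-1})$. So for large $m$ there is a nonzero $P\in R_m$ with $P,\delta P,\dots,\delta^lP\in I$.

\smallskip\noindent{\bf $\bullet$ Counting.}
Write each $\delta^jP$ as a combination of the $b_i$. Let $\fp$ be one of the divisors to be counted, with $\kappa_f(\fp)=0$. Then $(\delta^jP)_f$ vanishes along $\fp$ for $0\leq j\leq l$. Since $a_f$ is transverse to $\fp$, this gives $\ord_\fp P_f\geq l+1$. By the First Main Theorem, these divisors have counting function at most
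\[
\frac{T(r,P_f)+O(1)}{l+1}\leq\frac{c_2}{\lambda}T_f(r)+S_f(r).
\]
The divisors with $\kappa_f(\fp)>0$ contribute $S_f(r)$.
\end{proof}

The estimate shows that almost all zeros and poles are accounted for by unramified valuations.

\begin{proposition}\label{prop:val}
Let $u_1,\dots,u_h\in F^\times$ and $\eps>0$. For almost all $f$ there is a set $\mathcal P_f$ of prime divisors of $\C^p$ with the following properties.
\begin{enumerate}
\item The divisor $\sum_{\fp\in\mathcal P_f}\max_i|\ord_\fp u_{i,f}|\,\fp$ has counting function at most $\eps T_f(r)+S_f(r)$.
\item If $\fp\notin\mathcal P_f$, then either $\ord_\fp u_{i,f}=0$ for all $i$, or there is an unramified valuation $v$ with $\ord_\fp u_{i,f}=v(u_i)$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat the prime divisors over one chart $U$. Let $R'$ be the integral closure of the regular ring $R_U$ in $F$. Choose $0\neq s\in R_U$ with $su_i^{\pm1}\in R'$ for all $i$. By Lemma~\ref{lem:simple} there is an identity $1=\sum_{|\alpha|\leq l}a_\alpha\partial^\alpha s$ in $R_U^\natural$. By \eqref{eq:kappa}, it gives $\ord_\fp s_f\leq l+\kappa_f(\fp)$. Hence
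\begin{equation}\label{eq:bounded}
|\ord_\fp u_{i,f}|\leq l+2\kappa_f(\fp).
\end{equation}

Let $\fq\subset R_U$ be a minimal prime over $(s)$. Choose generators of $\fq$, one of which, $t$, is a uniformizer of $(R_U)_\fq$. The ring $R'_\fq$ is a semilocal principal ideal domain. Let $t_1,\dots,t_b\in R'$ represent its prime elements, with valuations $v_1,\dots,v_b$. Put $u_0=t$ and write
\begin{equation}\label{eq:factor}
u_i=\gamma_i\prod_{a=1}^bt_a^{v_a(u_i)}\qquad(0\leq i\leq h),
\end{equation}
where the $\gamma_i$ are units of $R'_\fq$. Choose $c\in R_U\setminus\fq$ with $c\gamma_i^{\pm1}\in R'$ for all $i$.

The ideal $\fq R_U^\natural$ is a prime of height one, generated by $t$ in its local ring. It is not a differential ideal, by Lemma~\ref{lem:simple}. So $\partial_jt\notin\fq R_U^\natural$ for some $j$. Let $I_\fq\subset R_U^\natural$ be generated by the generators of $\fq$ together with $c\,\partial_jt$. Theorem~\ref{thm:gcd} applies to this ideal.

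Finally, a power of the product of the finitely many primes $\fq$ lies in $(s)$. We include the coefficients of the corresponding identities in the definition of $\kappa_f$. Let $\mathcal P_f$ consist of the $\fp$ with $\kappa_f(\fp)>0$, and of those along which all generators of some $I_\fq$ vanish. Property (1) follows from \eqref{eq:bounded} and Theorem~\ref{thm:gcd}, applied with a smaller $\eps$.

Let $\fp\notin\mathcal P_f$. If $\ord_\fp s_f=0$, then all $u_{i,f}$ have order zero. Otherwise, all generators of some $\fq$ vanish along $\fp$. Then $c_f$ and $\partial_jt_f$ have order zero. So $\ord_\fp t_f=1$, and every $\gamma_{i,f}$ has order zero. Equation \eqref{eq:factor} for $i=0$ gives
\[
1=\sum_av_a(t)\ord_\fp t_{a,f},
\]
where $v_a(t)\geq1$ and $\ord_\fp t_{a,f}\geq0$. Hence exactly one $t_{a,f}$ vanishes along $\fp$. It vanishes simply, and $v_a(t)=1$. So $v_a$ is unramified, and \eqref{eq:factor} gives (2) with $v=v_a$.
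\end{proof}

\section{Proof of the Main Theorem}

We shall construct a meromorphic section of $f^*\cO(-K_{\overline X}-D-E)$. Proposition~\ref{prop:prox} will bound its size, and Proposition~\ref{prop:val} will bound its poles. Put $n=\dim X$ and $d=\operatorname{tr.deg}F/K$.

By Lemma~\ref{lem:kolchin}, some invariant form on $A$ restricts to a nowhere vanishing form $\mu_B$ of top degree on $B$. Choose a basis $\chi_1,\dots,\chi_k$ of $\Lambda'$ and put
\[
\mu=\mu_B\wedge d\log e_{\chi_1}\wedge\dots\wedge d\log e_{\chi_k}\in\Omega^d_{F/K}.
\]
This form does not depend on the chart. It has neither zeros nor poles on $\operatorname{Spec}R_U$, and it has a simple pole at each $v_\rho$. By the Hurwitz formula, a simple pole remains simple under ramification. Thus
\begin{equation}\label{eq:mu}
v(\mu)=0\ \text{ for unramified }v,\qquad v(\mu)=-1\ \text{ for toric }v.
\end{equation}
The next lemma is the adjunction formula for a covering family of subvarieties of $X$.

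\begin{lemma}\label{lem:adj}
There is a nonzero $\C(X)$-linear map $\Omega^n_{\C(X)/\C}\to\Omega^d_{F/K}$, written $\Omega\mapsto\Omega^\flat$, with the following property. For every divisorial valuation $v$ of $F/K$ and all $u_1,\dots,u_n\in\C(X)^\times$,
\[
v\bigl((d\log u_1\wedge\dots\wedge d\log u_n)^\flat\bigr)\geq-1,
\]
and $v\bigl((du_1\wedge\dots\wedge du_n)^\flat\bigr)\geq0$ if all $v(u_j)\geq0$.
\end{lemma}

\begin{proof}
The subspace $\Omega_{\C(X)/\C}\otimes F$ of $\Omega_{F/\C}$ has dimension $n$. It maps onto $\Omega_{F/K}$, since $F$ is finite over $K(x)$. The kernel has dimension $n-d$ and lies in $\Omega_{K/\C}\otimes F$. So there are derivations $\eta_1,\dots,\eta_{n-d}$ of $K/\C$ which restrict to a basis of the dual of this kernel. Extend them to $F$. For derivations $\zeta_1,\dots,\zeta_d$ of $F/K$, set
\[
\Omega^\flat(\zeta_1,\dots,\zeta_d)=\Omega(\zeta_1,\dots,\zeta_d,\eta_1,\dots,\eta_{n-d}).
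\]
This map is nonzero. It does not depend on the extensions, because two extensions differ by a derivation of $F/K$, and any $d+1$ such derivations are dependent.

Given $v$, choose a uniformizer $t_1$ and units $t_2,\dots,t_d$ whose residues form a transcendence basis over $K$. The valuation ring $\cO_v$ is unramified over $K[t_1,\dots,t_d]_{(t_1)}$. Extend the $\eta_i$ so that they kill all $t_j$. Then the $\eta_i$ and the $\partial/\partial t_j$ preserve $\cO_v$, which proves the second inequality. After $\partial/\partial t_1$ is replaced by $t_1\partial/\partial t_1$, each of these derivations $\zeta$ also preserves the maximal ideal. So $\zeta u/u\in\cO_v$ for all $u\in F^\times$, which proves the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails for some $\eps$. Then the nonconstant maps which are not contained in $E$ and violate \eqref{eq:main} have Zariski dense union. So does a countable subset $\mathcal S$ of them. We apply the preceding sections to $\mathcal S$, and show that almost all of its members satisfy \eqref{eq:main}. This will be a contradiction.

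Cover $\overline X$ by finitely many affine open sets $X_i$ with \'etale coordinates $u_{i1},\dots,u_{in}$, such that $D$ and $E$ are defined by products $a_i$ and $b_i$ of disjoint subsets of these coordinates. The form
\[
\Omega_i=\frac{du_{i1}\wedge\dots\wedge du_{in}}{a_ib_i}
\]
generates $\omega=\cO(K_{\overline X}+D+E)$ on $X_i$. Put $\tau_i=\Omega_i^\flat/\mu\in F^\times$. Since $\tau_i/\tau_j=\Omega_i/\Omega_j$, the expressions $\tau_{i,f}\,\Omega_i^{-1}$ define a nonzero meromorphic section $\tau_f$ of $f^*\omega^{-1}$. Fix a smooth metric on $\omega$. The First Main Theorem gives
\begin{equation}\label{eq:FMT}
T_f(r,\omega)\leq N\bigl(r,(\tau_f)_\infty\bigr)+m\bigl(r,\|\tau_f\|\bigr)+O(1),
\end{equation}
where $(\tau_f)_\infty$ is the polar divisor.

\smallskip\noindent{\bf $\bullet$ The proximity term.}
Put $J_i=(d\log u_{i1}\wedge\dots\wedge d\log u_{in})^\flat/\mu$. By Lemma~\ref{lem:adj} and \eqref{eq:mu}, we have $v(J_i)\geq0$ for every toric $v$. So $m(r,J_{i,f})=S_f(r)$ by Proposition~\ref{prop:prox}. Now $\tau_i/J_i$ is a product of coordinates, and hence is bounded on compact subsets of $X_i$. Such compact subsets can be chosen to cover $\overline X$. Therefore $\|\tau_f\|\leq c\max_i|J_{i,f}|$ for a constant $c$, and
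\begin{equation}\label{eq:m}
m\bigl(r,\|\tau_f\|\bigr)=S_f(r).
\end{equation}

\smallskip\noindent{\bf $\bullet$ The counting term.}
Apply Proposition~\ref{prop:val}, with $\eps/2$, to all the $\tau_i,a_i,b_i$ and to finite sets of nonzero generators of the algebras $\cO(X_i)$. Let $\fp$ be a pole of $\tau_f$, and choose $i$ such that $f(\fp)$ meets $X_i$. Then $\ord_\fp\tau_f=\ord_\fp\tau_{i,f}$. So the poles in $\mathcal P_f$ contribute at most $(\eps/2)T_f(r)+S_f(r)$.

Suppose that $\fp\notin\mathcal P_f$, and let $v$ be the unramified valuation given by the proposition. The generators of $\cO(X_i)$ have no pole along $\fp$, so $\cO(X_i)\subset\cO_v$. Also $v(a_i)=0$, because $f$ omits $D$. By \eqref{eq:mu},
\[
\ord_\fp\tau_f=v(\tau_i)=v(\Omega_i^\flat).
\]
By Lemma~\ref{lem:adj}, this number is at least $-1$, and it is nonnegative if $v(b_i)=0$. Hence the pole is simple, and $\ord_\fp(b_i\circ f)=v(b_i)>0$. That is, $\fp$ is a component of $f^*E$. We conclude that
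\begin{equation}\label{eq:N}
N\bigl(r,(\tau_f)_\infty\bigr)\leq N_f^{[1]}(r,E)+\frac\eps2T_f(r)+S_f(r).
\end{equation}
Together, \eqref{eq:FMT}, \eqref{eq:m} and \eqref{eq:N} give \eqref{eq:main} for almost all $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:GGL}]
Suppose that $X$ is of log general type, and write $X=\overline X\setminus D$ as in the Main Theorem. For some $k$ we have $k(K_{\overline X}+D)\sim H+\Delta$ with $\Delta$ effective. Every entire curve not contained in $\Delta$ satisfies $T_f(r,H)\leq kT_f(r,K_{\overline X}+D)+O(1)$. Apply Theorem~\ref{thm:main} with $E=0$ and $\eps=1/(2k)$. It follows that all entire curves lie in $Z\cup\Delta$.

For the converse we use two addition theorems for the logarithmic Kodaira dimension $\bar\kappa$. Let $X\to S$ be a dominant morphism of smooth varieties, and let $\Phi$ be a component of a very general fiber. If $S$ is of log general type, then $\bar\kappa(X)=\bar\kappa(\Phi)+\dim S$; see \cite{Fuj}. If $\Phi$ is of log general type, then $\bar\kappa(X)\geq\dim\Phi+\bar\kappa(S)$; see \cite{KP}.

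Assume that $X$ is not of log general type. We show by induction on $\dim X$ that its entire curves are Zariski dense. We may pass to finite \'etale covers and proper modifications. Very general fibers of a fibration inherit a big representation. If $\bar\kappa(X)>0$, we apply the induction hypothesis to the fibers of the logarithmic Iitaka fibration. If $X$ dominates a positive-dimensional variety of log general type, the first addition theorem lets us apply it to the fibers of that map.

By Theorem~\ref{thm:CDY} and Proposition~\ref{prop:solv}, we are left with the case where $\bar\kappa(X)\leq0$ and $X$ has a generically finite morphism to a torus bundle $M\to A$. A variety which is generically finite over a semi-abelian variety has a big reductive representation, so Theorem~\ref{thm:A} applies to it. This covers the components $\Phi$ of very general fibers of $X$ over its image in $A$. If they are not of log general type, their entire curves are dense, and we are done. If they are, the second addition theorem gives $0\geq\bar\kappa(X)\geq\dim\Phi$, because subvarieties of $A$ have nonnegative Kodaira dimension. Then $X\to A$ is generically finite, and Theorem~\ref{thm:A} applies to $X$ itself.
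\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} R.~Aguilar Aguilar and F.~Campana, \emph{The nilpotent quotients of normal quasi-projective varieties with proper quasi-Albanese map}, preprint, 2023.

\bibitem{Ara} D.~Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem{ACM} E.~Artal Bartolo, J.~I.~Cogolludo-Agust\'in and D.~Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. \textbf{17} (2013), 273--309.

\bibitem{Bru} Y.~Brunebarbe, \emph{Hyperbolicity in presence of a large local system}, arXiv:2207.03283.

\bibitem{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225; reissued in three parts, of which Part I is arXiv:2511.04405.

\bibitem{DY} Y.~Deng and K.~Yamanoi, \emph{Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications}, arXiv:2403.16199.

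\bibitem{Fuj} O.~Fujino, \emph{Notes on the weak positivity theorems}, Adv. Stud. Pure Math. \textbf{75} (2017), 73--118.

\bibitem{GSW} J.~Guo, C.-L.~Sun and J.~T.-Y.~Wang, \emph{A truncated second main theorem for algebraic tori with moving targets and applications}, arXiv:2103.16087.

\bibitem{Hain} R.~Hain, \emph{The de Rham homotopy theory of complex algebraic varieties I}, K-Theory \textbf{1} (1987), 271--324.

\bibitem{Kat} L.~Katzarkov, \emph{Nilpotent groups and universal coverings of smooth projective varieties}, J. Differential Geom. \textbf{45} (1997), 336--348.

\bibitem{Kol} E.~R.~Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, New York, 1973.

\bibitem{KP} S.~Kov\'acs and Zs.~Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension}, J. Amer. Math. Soc. \textbf{30} (2017), 959--1021.

\bibitem{Mor} J.~Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES \textbf{48} (1978), 137--204.

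\bibitem{NW} J.~Noguchi and J.~Winkelmann, \emph{Nevanlinna Theory in Several Complex Variables and Diophantine Approximation}, Grundlehren Math. Wiss. \textbf{350}, Springer, Tokyo, 2014.

\bibitem{NWY} J.~Noguchi, J.~Winkelmann and K.~Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008), 469--503.

\bibitem{Rog} V.~Rogov, \emph{O-minimal geometry of higher Albanese manifolds}, preprint, 2025.

\bibitem{Vit} A.~L.~Vitter, \emph{The lemma of the logarithmic derivative in several complex variables}, Duke Math. J. \textbf{44} (1977), 89--104.

\bibitem{Wang} Z.~Wang, \emph{Holomorphic maps from $\C^p$ into semi-abelian varieties}, arXiv:2609.05768.

\bibitem{Y04} K.~Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004), 749--788.

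\bibitem{Y15} K.~Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Int. J. Math. \textbf{26} (2015), 1541006.

\end{thebibliography}
\end{document}
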